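\documentclass{amsart}
\usepackage{mathtools,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\lf}{\lfloor}
\newcommand{\rf}{\rfloor}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\renewcommand{\S}{\mathbb{S}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathrm{T}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{remark}[lem]{Remark}
\newtheorem{assum}{Assumption}
\numberwithin{equation}{section}

\title[Upper tails, the KPZ relation and superdiffusivity in FPP]
{Upper tails, the KPZ relation and superdiffusivity in first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In first-passage percolation on $\Z^d$, let $\chi(u)$ be the growth exponent of $\E|\T(0,nu)-n\mu(u)|$ and let $\xi(u)$ be the wandering exponent of the geodesic in direction $u$. We prove both inequalities in the KPZ relation $\chi=2\xi-1$, each on its own set of directions, with no hypothesis on the limit shape, the existence of exponents or concentration. In almost every direction, deviations of $\T(0,nu)$ above $n\mu(u)+n^a$ have stretched exponential probability once $a>\max\{2\xi-1,0\}$, and so $\chi\le\max\{2\xi-1,0\}$. For almost every normal vector of the limit shape, $\chi\ge 2\xi-1$ in the corresponding direction. Thus $\chi=\max\{2\xi-1,0\}$ whenever the exponents do not depend on the direction. For atomless weights we obtain $\xi\ge 3/5$ when $d=2$ and $\xi\ge1/2$ when $d=3$, in almost every direction. In the plane we prove superdiffusivity at every scale: most point-to-point geodesics of length $n$ wander by at least $cn^{3/5}$.
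\end{abstract}

\maketitle

\section{Introduction and Main results}
\subsection{Introduction}

First-passage percolation (FPP), which goes back to Hammersley and Welsh \cite{HW65}, is the random metric obtained by giving independent lengths to the edges of a lattice. At distance $n$, the metric should differ from a deterministic norm by $n^{\chi}$, and geodesics should differ from straight lines by $n^{\xi}$. The theory of Kardar, Parisi and Zhang \cite{KPZ86,KS91} predicts that
\begin{equation}\label{eq:kpz}
\chi=2\xi-1
\end{equation}
in every dimension, and that planar geodesics are superdiffusive, with $\xi=2/3$. On the lattice, the existing proofs of \eqref{eq:kpz} rest on unverified hypotheses, and superdiffusivity has been established only for variants of the model in which an endpoint is free. This paper gives unconditional results on both questions. We refer to \cite{ADH} for background.

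Let $d\ge2$, and let $(\tau_e)$ be i.i.d.\ non-negative random variables indexed by the nearest-neighbor edges of $\Z^d$. For a path $\gamma$ put $\T(\gamma)=\sum_{e\in\gamma}\tau_e$. For $x,y\in\R^d$ put
\[
\T(x,y)=\inf_{\gamma:\lf x\rf\to\lf y\rf}\T(\gamma),
\]
where the integer part is taken in each coordinate. A \emph{geodesic} is a self-avoiding path attaining the infimum. Let $p_c(d)$ be the critical probability of bond percolation.

\begin{assum}\label{assum}
$\P(\tau_e=0)<p_c(d)$, and $\E e^{\alpha\tau_e}<\infty$ for some $\alpha>0$.
\end{assum}

Under this assumption geodesics exist, and the time constant $\mu(x)=\lim_n n^{-1}\T(0,nx)$ is a norm \cite{Kes86,ADH}. Its unit ball is the \emph{limit shape}.

Our starting point is the upper tail
\begin{equation}\label{eq:tail}
\P\big(\T(0,nx)>n\mu(x)+t\big).
\end{equation}
Cosco and Nakajima \cite{CN} found its decay for $t$ of order $n$ under Weibull tail conditions, and they began the study of the regime $t/n\to0$. We ask how small $t$ can be while \eqref{eq:tail} remains very small. The upper bounds in \cite{CN} send independent paths through many parallel slabs of fixed width. We use slabs as wide as the wandering of a geodesic, and this turns the question about \eqref{eq:tail} into one half of \eqref{eq:kpz}.

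\subsection{Main results}

We say that events $A_n$ hold \emph{with overwhelming probability} (w.o.p.) if $\P(A_n^c)\le\exp(-n^c)$ for some $c>0$ and all large $n$. Let $D(x)$ be the largest Euclidean distance from the segment $[0,\lf x\rf]$ to a vertex of a geodesic between $0$ and $\lf x\rf$. For $u$ in the Euclidean unit sphere $\S^{d-1}$, define
\begin{align*}
\chi(u)&=\inf\{a>0:\ \E|\T(0,nu)-n\mu(u)|=O(n^a)\},\\
\chi^+(u)&=\inf\{a>0:\ \T(0,nu)\le n\mu(u)+n^a\text{ w.o.p.}\},\\
\xi(u)&=\inf\{b>0:\ \P(D(nu)\le n^b)\to1\}.
\end{align*}
These are upper exponents, so they always exist. The exponent $\chi^+$ marks the onset of the upper tail. We will see in Section~\ref{sec:sqrt} that $\chi\le\chi^+\le1/2$ and $\xi\le1$. ``Almost every'' refers to surface measure on $\S^{d-1}$.

\begin{thm}\label{thm:direction}
Under Assumption~\ref{assum}, for almost every $u\in\S^{d-1}$,
\[
\chi(u)\le\chi^+(u)\le\max\{2\xi(u)-1,0\}.
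\]
\end{thm}

The opposite inequality has a dual form. For almost every $p\in\S^{d-1}$, the function $y\mapsto p\cdot y$ has a unique maximizer on the limit shape. We denote its direction by $u_p\in\S^{d-1}$.

\begin{thm}\label{thm:normal}
Under Assumption~\ref{assum}, for almost every $p\in\S^{d-1}$,
\[
\chi(u_p)\ge2\xi(u_p)-1.
\]
\end{thm}

Call $u$ \emph{curved} if $\mu$ is twice differentiable at $u$ in the sense of Alexandrov, with Hessian of rank $d-1$. This means that the limit shape has finite, non-zero Gauss curvature in direction $u$.

\begin{cor}[KPZ relation]\label{cor:kpz}
Let Assumption~\ref{assum} hold.
\begin{enumerate}
\item[(i)] If $\chi(u)$ and $\xi(u)$ do not depend on $u$, then $\chi=\max\{2\xi-1,0\}$.
\item[(ii)] For almost every curved $u$, $\chi(u)=\chi^+(u)=\max\{2\xi(u)-1,0\}$.
\end{enumerate}
If $d\le3$ and the weights are atomless, the maximum can be replaced by $2\xi-1$ in both statements.
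\end{cor}

The two theorems also give explicit bounds.

\begin{cor}\label{cor:explicit}
Let Assumption~\ref{assum} hold and let the weights be atomless.
\begin{enumerate}
\item[(i)] If $d=2$, then $\xi(u)\ge3/5$ for almost every $u$, and $\chi(u_p)\ge1/5$ for almost every $p$.
\item[(ii)] If $d\ge3$, then $\xi(u)\ge1/(d-1)$ for almost every $u$.
\end{enumerate}
\end{cor}

A lower bound on an upper exponent concerns only a sequence of scales. In the plane, a separate argument proves superdiffusivity at every scale, with high probability and with no loss in the power.

\begin{thm}\label{thm:plane}
Let $d=2$ and let the weights be atomless with finite mean. For every $\eta>0$ there is $c>0$ such that, for all large $n$,
\[
\frac1{n+1}\sum_{k=0}^{n}\P\big(D((n,k))\le c\,n^{3/5}\big)\le\eta .
\]
\end{thm}

By lattice symmetry, the same holds for the average over all endpoints with $|x|_\infty=n$. All the results above apply to exponential weights, that is, to the Eden model.

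\begin{remark}
We do not prove \eqref{eq:kpz} in any prescribed direction. The sets of directions in Theorems~\ref{thm:direction} and~\ref{thm:normal} could be disjoint if almost no direction is curved, and we do not rule this out. For $d\ge4$ we do not exclude the case $\chi=0$, $\xi<1/2$. Note also that $\chi$ measures the distance from $n\mu(u)$, and so includes the non-random fluctuation.
\end{remark}

\subsection{Related works and discussion}

Chatterjee \cite{Cha13} proved \eqref{eq:kpz} on the lattice, assuming that the exponents exist in a strong sense. He requires exponential tails for $\T-\E\T$ at scale $n^{\chi+\e}$ and for $D$ at scale $n^{\xi+\e}$, together with matching lower bounds at all scales, all uniformly in the direction. Auffinger and Damron \cite{AD14} gave a simpler proof under hypotheses of the same kind. These hypotheses have not been verified for any weight distribution. Corollary~\ref{cor:kpz}(i) keeps only the independence of the direction, and Theorems~\ref{thm:direction} and~\ref{thm:normal} keep none of them. From these papers we take the idea of comparing translated cylinders through shorter connecting paths, and of treating the two inequalities in different directions.

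Newman and Piza \cite{NP95} proved $2\xi-1\le\chi'$ in directions of curvature, where $\chi'$ is an almost sure fluctuation exponent for the whole shape. They deduced $\chi'\ge1/5$ in the plane. Theorem~\ref{thm:normal} replaces $\chi'$ by a first moment in the direction itself. Licea, Newman and Piza \cite{LNP96} obtained $\xi\ge1/2$, and $\xi\ge3/5$ for $d=2$, for exponents defined through point-to-hyperplane passage times. For point-to-point geodesics their bound is $1/(d+1)$, valid in every direction. To our knowledge, Theorem~\ref{thm:plane} and Corollary~\ref{cor:explicit} are the first unconditional proofs of superdiffusivity for point-to-point geodesics in standard FPP.

More is known for rotationally invariant models, whose limit shape is a ball. Basu, Sidoravicius and Sly \cite{BSS23,BSS26} study scaling relations and variance bounds in the plane, and Armstrong and Bou-Rabee \cite{AB26} prove $\chi<1/2$ in every dimension. For exponential weights on $\Z^2$, strict convexity and differentiability of the limit shape were announced in \cite{OAI26}. These properties do not give second-order information on $\mu$, and we do not use them.

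Theorem~\ref{thm:direction} is proved by a bootstrap. A very long geodesic that stays in a thin cylinder contains a piece whose excess over $\mu$ is unusually small. One of many independent copies of the cylinder therefore contains such a piece with overwhelming probability. The amplification by parallel copies is the device of \cite{Kes86,CZ03,CN}. To reach the good copy we need tail bounds in neighboring directions. The Lebesgue density theorem supplies them, and so replaces the uniformity assumed in \cite{Cha13}.

For Theorem~\ref{thm:normal}, a stopping argument in the spirit of Ottaviani's inequality replaces the usual union bound. It controls all endpoints at once from a first moment along a single ray.

For Theorem~\ref{thm:plane}, the classical path-crossing inequality (see \cite{AW99}) makes the mean passage time across a strip convex in the endpoint. Exchanging the endpoints of two paths at distance $w$ then costs $O(w^2/n)$ for most endpoints. If geodesics were straight on scale $w$, this cost could not be concentrated in an interval much shorter than $\sqrt{n/w}$. The perturbation behind the last claim follows \cite{WA90,NP95,LNP96}; see also \cite{DEP24}.

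\subsection{Notation and terminology}
\begin{itemize}
\item $|x|$ is the Euclidean norm, $|A|$ is the cardinality of a set, and $t_+$, $t_-$ are the positive and negative parts of $t\in\R$.
\item The constants $c,C>0$ may change from line to line. They never depend on $n$.
\item By Alexandrov's theorem, a convex function $\varphi$ on $\R^d$ is twice differentiable almost everywhere. At such a point $u$ its subdifferential is differentiable, and
\begin{equation}\label{eq:alex}
\varphi(v)\le\varphi(u)+\nabla\varphi(u)\cdot(v-u)+C|v-u|^2\quad\text{for $v$ near $u$}.
\end{equation}
See \cite[Section~1.5 and its notes]{Sch14}. If $\varphi$ is a norm, homogeneity shows that this applies to almost every $u\in\S^{d-1}$, and that $\varphi(u)=\nabla\varphi(u)\cdot u$.
\item If $u$ is a density point of $E\subset\S^{d-1}$ and $f\perp u$ is fixed, then $E$ contains a point within $o(\rho)$ of $u+\rho f$ as $\rho\to0$.
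\end{itemize}

\section{Preliminaries}
\subsection{Square-root bounds}\label{sec:sqrt}

Under Assumption~\ref{assum}, for $x\in\Z^d$ with $|x|_1>1$ and $t\ge0$,
\begin{gather}
\P\big(|\T(0,x)-\E\T(0,x)|\ge t|x|^{1/2}\big)\le Ce^{-ct},\label{eq:conc}\\
\mu(x)\le\E\T(0,x)\le\mu(x)+C|x|^{1/2}\log|x|.\label{eq:mean}
\end{gather}
The first bound is a weak form of \cite[Theorem~1.1]{DHS14} and goes back to Kesten \cite{Kes93}. The second is \cite[Theorem~3.2]{Ale97}.

\begin{lem}\label{lem:sqrt}
There is $C_1\ge1$ such that, for every $\e>0$, the following hold w.o.p.\ for all $x,y\in\Z^d$ with $|x|,|y|\le n$.
\begin{enumerate}
\item[(i)] $|\T(x,y)-\mu(y-x)|\le n^{1/2+\e}$.
\item[(ii)] Every vertex $v$ of a geodesic from $x$ to $y$ satisfies $|v|\le C_1n$. Moreover, for every linear form $\ell\le\mu$,
\[
\ell(x)-\Delta\le\ell(v)\le\ell(y)+\Delta,\qquad\Delta=\mu(y-x)-\ell(y-x)+n^{1/2+\e}.
\]
\end{enumerate}
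\end{lem}

\begin{proof}
Part (i) follows from \eqref{eq:conc}, \eqref{eq:mean} and a union bound. For neighboring $x,y$ one uses the exponential moment instead.

Choose $C_1$ so that $|v|\ge C_1n$ implies $\mu(v-x)\ge\mu(y-x)+n$. Apply (i) with $C_1n+1$ and $\min\{\e/2,1/4\}$ in place of $n$ and $\e$. The first vertex $v$ of a geodesic with $|v|>C_1n$ would have $\T(x,v)>\T(x,y)$, so there is no such vertex. For a vertex $v$ of a geodesic we have $\T(x,v)+\T(v,y)=\T(x,y)$. Since $|\ell|\le\mu$,
\[
|\ell(v-x)|+|\ell(y-v)|\le\mu(y-x)+n^{1/2+\e}=\ell(y-x)+\Delta,
\]
which gives (ii).
\end{proof}

In particular $\chi^+\le1/2$ and $\xi\le1$. The lower bound in \eqref{eq:mean} gives
\[
\E|\T(0,nu)-n\mu(u)|\le2\,\E(\T(0,nu)-n\mu(u))_++C.
\]
Since $\E\T(0,nu)^2\le Cn^2$, the Cauchy--Schwarz inequality now shows that $\chi\le\chi^+$.

\subsection{A small-ball estimate}

The next lemma is used only for Corollary~\ref{cor:explicit} and Theorem~\ref{thm:plane}. It needs no moment condition.

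\begin{lem}\label{lem:smallball}
Let the weights be atomless. For each $M\in\N$ there are $c_M,K_M>0$ with the following property. Suppose that
\begin{itemize}
\item $V\ge1$, $n\ge K_M\sqrt V$, and $R$ is a set of at most $V$ edges;
\item $\mathcal P$ is a finite non-empty family of self-avoiding paths, each containing at least $n/4$ consecutive edges that belong to $R$;
\item $g$ is a real measurable function of the weights, non-decreasing in $\tau_e$ for every $e\in R$.
\end{itemize}
Then $f=\min_{\gamma\in\mathcal P}\T(\gamma)+g$ satisfies $\P(f\in I)\le3/M$ for every interval $I$ of length at most $c_Mn/\sqrt V$.
\end{lem}

\begin{proof}
Let each edge of $R$, independently and at rate one, replace its weight by the minimum of that weight and a fresh copy of $\tau_e$. Let $\tau^s$ be the configuration at time $s$, and let $F$ be the distribution function of $\tau_e$. For $e\in R$,
\[
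\P(\tau_e^s>t)=(1-F(t))e^{-sF(t)}.
\]
As $F$ is continuous, the law of $\tau_e^s$ has density $e^{-sF}(1+s(1-F))\in[1-s,1+s]$ with respect to the law of $\tau_e$. Put $s_i=i/(M^2\sqrt V)$ for $0\le i\le M$. The total variation distance between the laws of $\tau^{s_i}$ and $\tau$ is at most
\begin{equation}\label{eq:tv}
\tfrac12\big((1+s_M^2)^V-1\big)^{1/2}\le1/M.
\end{equation}

Fix $p_0>0$ with $4d\sqrt{2p_0}\le1/2$, and $t_0<t_1$ with $F(t_0)=p_0/2$ and $F(t_1)=p_0$. Let $L=\lceil n/4\rceil$. At time $s_i\le1$, each weight is at most $t_1$ with probability at most $2p_0$. So the probability that some self-avoiding path of $L$ edges in $R$ has at least $L/2$ such weights is at most
\[
2V(2d)^L2^L(2p_0)^{L/2}\le2n^2\,2^{-n/4},
\]
provided $K_M\ge1$. Outside this event, a minimizing path of $\mathcal P$ at time $s_i$ has at least $L/2$ edges in $R$ of weight greater than $t_1$. Given $\tau^{s_i}$, each of them independently drops to a weight at most $t_0$ by time $s_{i+1}$, with probability $1-\exp(-p_0s_1/2)$. Meanwhile $g$ cannot increase. By the Chernoff bound there are $c_M$ and $K_M$ such that, with probability at least $1-1/M$,
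\[
f(\tau^{s_{i+1}})<f(\tau^{s_i})-c_Mn/\sqrt V\quad\text{for all }0\le i<M.
\]
On this event at most one of the $M+1$ values $f(\tau^{s_i})$ lies in $I$. By \eqref{eq:tv},
\[
(M+1)\big(\P(f\in I)-1/M\big)\le1+(M+1)/M,
\]
and the lemma follows.
\end{proof}

\section{The lower bound on the wandering exponent}

For $a\in(0,1)$ and $k\in\N$, let $E_{a,k}$ be the Borel set of $u\in\S^{d-1}$ such that
\[
\P\big(\T(0,nu)>n\mu(u)+n^a\big)\le\exp(-n^{1/k})\quad\text{for all integers }n\ge k.
\]
If $\chi^+(u)<a$, then $u\in E_{a,k}$ for some $k$. The following proposition improves the exponent $a$ as long as it exceeds $2\xi-1$.

\begin{prop}\label{prop:improve}
Let $a,b\in(0,1)$ with $a>2b-1$, and put $\e=\frac18(a-\max\{2b-1,0\})$. Let $u\in E_{a,k}$ be a density point of $E_{a,k}$ at which $\mu$ is twice differentiable. If $\xi(u)<b$, then
\[
\chi^+(u)\le a-\e\min\{a,1-a\}.
\]
\end{prop}

Fix $u$ as in the proposition and let $\ell(y)=\nabla\mu(u)\cdot y$, so that $\ell(u)=\mu(u)$. Constants in this section may depend on $u,a,b,k$. We set
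\begin{equation*}
\begin{gathered}
K=\lceil n^\e\rceil,\qquad m=\lceil n^{1-\e}\rceil,\qquad L=n-2m,\\
N=KL,\qquad w=2N^b,\qquad h=5K^2w.
\end{gathered}
\end{equation*}
We will go from $0$ to $nu$ by a connection of length about $m$, a fast path of length about $L$, and a second connection. Our choice of $\e$ gives
\begin{equation}\label{eq:errors}
m^a\le Cn^{a-\e a},\qquad\frac{N^a}K\le n^{a-\e(1-a)},\qquad\frac{h^2}m\le Cn^{2b-1+7\e}\le Cn^{a-\e}.
\end{equation}
The last bound also shows that $(h/m)^2\le Cn^{a-1}\to0$.

\subsection{Connections in nearby directions}

\begin{lem}\label{lem:connect}
With overwhelming probability, every $y\in\Z^d$ with $|y-mu|\le h$ satisfies
\[
\T(0,y)\le\ell(y)+C\big(m^a+h^2/m\big).
\]
\end{lem}

\begin{proof}
Let $\rho=h/m$ and let $f_1,\dots,f_{d-1}$ be an orthonormal basis of $u^\perp$. Since $u$ is a density point, there are $u_1,\dots,u_{2d-2}\in E_{a,k}$ that are positive multiples of vectors
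\[
u+\rho\,(\pm4d\,f_i+r_{i,\pm}),\qquad r_{i,\pm}\in u^\perp,\quad|r_{i,\pm}|=o(1).
\]
For large $n$, the convex hull of the vectors $\pm4df_i+r_{i,\pm}$ contains the ball of radius $2$ in $u^\perp$. Each $y$ in the statement is a positive multiple of $u+\rho v$ with $v$ in this ball. Hence $y=\sum_jt_ju_j$ with $t_j\ge0$ and $\sum_jt_j\le2m$. By \eqref{eq:alex}, $\mu(u_j)\le\ell(u_j)+C\rho^2$, so
\[
\sum_jt_j\mu(u_j)\le\ell(y)+Ch^2/m.
\]

Put $n_j=\lf t_j\rf$. Travel from $0$ to $y$ by the successive increments $\lf n_ju_j\rf$, followed by a bounded number of edges. If $n_j\ge m^a$, the $j$th increment takes time at most $n_j\mu(u_j)+(2m)^a$, except with probability $\exp(-m^{a/k})$. The other increments and the final edges can be covered by a fixed collection of at most $Cm^a$ edges. Their total weight is at most $Cm^a$ w.o.p., by the exponential moment. These estimates are uniform in $y$, and there are polynomially many $y$.
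\end{proof}

\subsection{A fast path in one of many cylinders}

\begin{lem}\label{lem:fast}
With overwhelming probability there are $y,y'\in\Z^d$ such that
\[
|y-mu|\le h,\qquad|\lf nu\rf-y'-mu|\le h,\qquad\T(y,y')\le\ell(y'-y)+2N^a/K.
\]
\end{lem}

\begin{proof}
Let $\mathcal C$ be the set of vertices within distance $w$ of the line $\R u$. We have $\xi(u)<b$ and $u\in E_{a,k}$. So, for large $n$, with probability at least $1/2$ there is a path $\gamma\subset\mathcal C$ from $0$ to $\lf Nu\rf$ with
\[
\T(\gamma)\le\ell(\lf Nu\rf)+2N^a.
\]
Let $z_0=0$ and $z_K=\lf Nu\rf$. For $0<j<K$, let $z_j$ be the first vertex of $\gamma$ with $z_j\cdot u\ge jL$. Then $|z_j-jLu|\le2w$ for all $j$. These vertices cut $\gamma$ into $K$ pieces $\gamma_0,\dots,\gamma_{K-1}$, and
\[
\sum_{j=0}^{K-1}\big(\T(\gamma_j)-\ell(z_{j+1}-z_j)\big)\le2N^a.
\]
One of the terms is at most $2N^a/K$.

Let $A_j$ be the event that some path $\gamma'\subset\mathcal C$, from a vertex $z$ with $|z-jLu|\le2w$ to a vertex $z'$ with $|z'-(j+1)Lu|\le2w$, satisfies $\T(\gamma')\le\ell(z'-z)+2N^a/K$. We have shown that $\P(A_j)\ge1/(2K)$ for some deterministic $j$. This event depends only on the edges inside $\mathcal C$.

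Take a unit vector $f\perp u$ and the lattice vectors
\[
v_i=\lf(m-jL)u+3iwf\rf,\qquad1\le i\le K^2.
\]
For large $n$ the cylinders $\mathcal C+v_i$ are disjoint, so the corresponding translates of $A_j$ are independent. At least one of them occurs with probability at least $1-e^{-K/2}$. The endpoints $y,y'$ of the resulting path are within $2w+3K^2w+\sqrt d$ of $mu$ and $(m+L)u$ respectively. As $n=L+2m$, they have the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:direction}}

\begin{proof}[Proof of Proposition~\ref{prop:improve}]
Let $x=\lf nu\rf$ and take $y,y'$ from Lemma~\ref{lem:fast}. Lemma~\ref{lem:connect} bounds $\T(0,y)$. The map $v\mapsto x-v$ preserves the law of the weights, so the same lemma bounds $\T(y',x)$. Both bounds hold for all admissible endpoints at once, so no independence is needed. Thus, w.o.p.,
\[
\T(0,x)\le\T(0,y)+\T(y,y')+\T(y',x)\le\ell(x)+C\big(m^a+h^2/m+N^a/K\big).
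\]
Now use \eqref{eq:errors} and $\ell(x)\le n\mu(u)+C$.
\end{proof}

For almost every $u$, the norm $\mu$ is twice differentiable at $u$, and $u$ is a density point of each set $E_{a,k}$ with rational $a$ that contains it. Suppose that such a $u$ has
\[
\chi^+(u)>\max\{2\xi(u)-1,0\}.
\]
Then $0<\chi^+(u)\le1/2$ and $\xi(u)<3/4$. Apply Proposition~\ref{prop:improve} with rational $a\downarrow\chi^+(u)$ and $b\downarrow\xi(u)$. The gain $\e\min\{a,1-a\}$ tends to a positive limit, so $\chi^+(u)<\chi^+(u)$. This contradiction proves the theorem.\qed

\section{The upper bound on the wandering exponent}

In Sections~\ref{sec:bridge} and~\ref{sec:maximal} we fix $a\in(0,1)$, $B>0$, a linear form $\ell$ and $u\in\S^{d-1}$ such that
\begin{equation}\label{eq:H}
\ell\le\mu,\qquad\ell(u)=\mu(u),\qquad\E|\T(0,nu)-n\mu(u)|\le Bn^a\quad\text{for all }n\ge1.
\end{equation}
The constants there depend only on $a$, $B$, $d$ and the law of the weights, and not on $\ell$ or $u$.

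\subsection{Bridges}\label{sec:bridge}

We call $\ell(v)$ the \emph{level} of $v$. A \emph{bridge} from $v$ to $v'$ is a path all of whose vertices after the first have level in $(\ell(v),\ell(v')]$. Put
\[
X(v,v')=\ell(v'-v)-\inf\{\T(\gamma):\gamma\text{ is a bridge from $v$ to $v'$}\}\in[-\infty,\infty).
\]
This variable depends only on the edges whose higher endpoint has level in $(\ell(v),\ell(v')]$. We first check that the restriction to bridges costs little.

\begin{lem}\label{lem:bridge}
For each power of two $r\ge4$ there is $y_r\in\Z^d$ with
\[
|y_r-ru|\le C,\qquad\E\big[X(0,y_r)_-\big]\le Cr^a.
\]
\end{lem}

\begin{proof}
Split $[0,r]$ into the two unit intervals at its ends and the intervals $[\rho,2\rho]$ and $[r-2\rho,r-\rho]$ for $\rho=1,2,4,\dots,r/4$. For each such interval $[s,s+\rho]$, join $\lf su\rf$ to $\lf(s+\rho)u\rf$ as follows. Use a geodesic if there is one inside the slab $\{0\le\ell\le r\mu(u)\}$. Otherwise use a fixed path of at most $C\rho$ edges within bounded distance of the segment.

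Apart from the two end intervals, $[s,s+\rho]$ is at distance at least $\rho$ from $0$ and from $r$. By Lemma~\ref{lem:sqrt}(ii) and $\ell(u)=\mu(u)$, the second alternative therefore has probability at most $C\exp(-\rho^c)$. By \eqref{eq:H} and the Cauchy--Schwarz inequality, the chosen path $\gamma$ satisfies
\[
\E\big(\T(\gamma)-\rho\mu(u)\big)_+\le B\rho^a+C.
\]
Concatenating gives a path from $0$ to $\lf ru\rf$ with levels in $[-C,\ell(\lf ru\rf)+C]$. The positive part of its excess time over $r\mu(u)$ has mean at most $Cr^a$.

Since $\ell(u)=\mu(u)\ge c$, some signed coordinate vector $e$ has $\ell(e)\ge c$. Add a sufficiently large bounded number $J$ of steps $e$ at each end of the path, and translate so that it starts at $0$. The result is a bridge from $0$ to $y_r=\lf ru\rf+2Je$.
\end{proof}

\subsection{A maximal inequality}\label{sec:maximal}

\begin{prop}\label{prop:maximal}
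Under \eqref{eq:H}, for all large $n$ and all $t>0$,
\[
\P\big(\exists z\in\Z^d,\ |z|\le n:\ \T(0,z)\le\ell(z)-t\big)\le\frac{Cn^a}t+\exp(-n^c).
\]
\end{prop}

\begin{proof}
We first treat bridges. Let $U\subset\Z^d$ be a finite set with levels in $(0,\ell(y_r)]$. We claim that
\begin{equation}\label{eq:maxbridge}
\theta:=\P\big(\exists z\in U:\ X(0,z)\ge t\big)\le Cr^a/t.
\end{equation}
List $U$ in order of non-decreasing level. Let $Z$ be the first $z$ in the list with $X(0,z)\ge t$, and let $Z=y_r$ if there is none. Put $Y=X(0,Z)$. Then $Y$ is integrable, and Lemma~\ref{lem:bridge} gives
\[
\E Y\ge\theta t-Cr^a.
\]
For each $z$, the event $\{Z=z\}$ and the variable $X(0,z)$ depend only on edges whose higher endpoint has level in $(0,\ell(z)]$. If we repeat the construction from $Z$, we therefore use only unexamined edges. Iterating, we obtain i.i.d.\ copies $(Z_i,Y_i)$ of $(Z,Y)$ such that $v_k=Z_1+\dots+Z_k$ satisfies
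\[
Y_1+\dots+Y_k\le\ell(v_k)-\T(0,v_k)\le\mu(v_k)-\T(0,v_k).
\]
Since $Z$ is bounded, $|v_k|=O(k)$. By Lemma~\ref{lem:sqrt}(i) and the Borel--Cantelli lemma, the right side is $o(k)$ almost surely. The law of large numbers gives $\E Y\le0$, which proves \eqref{eq:maxbridge}.

Now work on the event of Lemma~\ref{lem:sqrt}, and suppose that $|z|\le n$ and $\T(0,z)\le\ell(z)-t$. Take a geodesic from $0$ to $z$ and stop it at a vertex $z'$ of highest level. The stopped path stays in the ball of radius $C_1n$ and has passage time at most $\ell(z')-t$.

Choose a power of two $r\le Cn$ such that $\ell(y_r)>|\ell(v)|$ whenever $|v|\le C_1n$. A bridge from $-y_r$ to $0$ followed by the stopped path is a bridge from $-y_r$ to $z'$. Hence
\[
X(-y_r,z')\ge X(-y_r,0)+t.
\]
So either $X(-y_r,0)\le-t/2$, or $X(-y_r,z')\ge t/2$ for some $|z'|\le C_1n$. The first event has probability at most $Cn^a/t$, by Lemma~\ref{lem:bridge} and Markov's inequality. For the second, translate by $y_r$ and apply \eqref{eq:maxbridge} with $4r$ in place of $r$ and $U=\{y_r+v:v\in\Z^d,\ |v|\le C_1n\}$.
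\end{proof}

\subsection{Proof of Theorem~\ref{thm:normal}}

Let $\mu^*(q)=\max\{q\cdot y:\mu(y)\le1\}$ be the dual norm, and let $\ell_q(y)=q\cdot y/\mu^*(q)$. If $\mu^*$ is differentiable at $q\in\S^{d-1}$, then $u_q$ is defined, $\nabla\mu^*(q)=u_q/\mu(u_q)$, and $\ell_q\le\mu$ with equality at $u_q$. Let $G_{a,B}$ be the Borel set of such $q$ for which $(\ell_q,u_q)$ satisfies \eqref{eq:H}. It suffices to prove that
\begin{equation}\label{eq:goal}
\xi(u_p)\le(1+a)/2
\end{equation}
whenever $p\in G_{a,B}$ is a density point of $G_{a,B}$ at which $\mu^*$ is twice differentiable. Indeed, we can then take the union over rational $a\in(0,1)$ and integer $B$.

Write $u=u_p$, $\ell=\ell_p$, $x^*=u/\mu(u)$ and $x=\lf nu\rf$. By \eqref{eq:alex}, $\mu^*(q)\le q\cdot x^*+C|q-p|^2$ for $q$ near $p$. Thus
\begin{equation}\label{eq:dualcurv}
1-C|q-p|^2\le\ell_q(x^*)\le1.
\end{equation}
Fix $a'\in(a,1)$ and put $t=n^{a'}$ and $\delta=n^{(a'-1)/2}$. Let $f_1,\dots,f_{d-1}$ be an orthonormal basis of $p^\perp$. Choose a set $\mathcal Q\subset G_{a,B}$ consisting of one point of the form $p\pm\delta f_i+o(\delta)$ for each $i$ and each sign.

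With probability tending to one, the following hold for all $q\in\mathcal Q$ and all $z\in\Z^d$ with $|z|\le2C_1n$:
\[
\T(0,z)\ge\ell_q(z)-t,\qquad\T(z,x)\ge\ell(x-z)-t,\qquad\T(0,x)\le\ell(x)+t.
\]
The first bound is Proposition~\ref{prop:maximal}. The second is the same proposition after the reflection $v\mapsto x-v$. The third follows from \eqref{eq:H} and Markov's inequality.

Assume these bounds and the event of Lemma~\ref{lem:sqrt}, and let $z$ be a vertex of a geodesic from $0$ to $x$. Then $\T(0,z)+\T(z,x)=\T(0,x)$ gives
\[
\ell_q(z)-\ell(z)\le3t\qquad\text{for all }q\in\mathcal Q.
\]
Write $z=\ell(z)x^*+z^\perp$, where $z^\perp\in p^\perp$. By \eqref{eq:dualcurv},
\[
\ell_q(z)-\ell(z)\ge\frac{q\cdot z^\perp}{\mu^*(q)}-Cn\delta^2.
\]
For large $n$, some $q\in\mathcal Q$ has $q\cdot z^\perp\ge\delta|z^\perp|/(2\sqrt d)$. Therefore
\[
|z^\perp|\le C(t/\delta+n\delta)\le Cn^{(1+a')/2}.
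\]
Lemma~\ref{lem:sqrt}(ii), with $\e=a'/2$, shows that $\ell(z)$ is within $Cn^{(1+a')/2}$ of $[0,\ell(x)]$. Hence $D(nu)\le Cn^{(1+a')/2}$ with probability tending to one. Letting $a'\downarrow a$ proves \eqref{eq:goal}.\qed

\section{Proof of Corollaries~\ref{cor:kpz} and~\ref{cor:explicit}}

\begin{proof}[Proof of Corollary~\ref{cor:explicit}]
We first show that, for every $u$,
\begin{equation}\label{eq:np}
\chi(u)\ge\frac{1-(d-1)\xi(u)}2 .
\end{equation}
This is a first-moment form of the inequality of \cite{WA90,NP95}. We may assume that there is $b$ with $\xi(u)<b<1/(d-1)$. Let $R$ be the set of edges whose endpoints lie within $n^b$ of the segment $[0,\lf nu\rf]$, and let $\mathcal P$ be the family of self-avoiding paths in $R$ from $0$ to $\lf nu\rf$. With probability tending to one, $\T(0,nu)=\min_{\mathcal P}\T$. Lemma~\ref{lem:smallball}, with $g=0$, $M=6$ and $V=Cn^{1+(d-1)b}$, gives
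\[
\P\big(|\T(0,nu)-n\mu(u)|\le c\,n^{(1-(d-1)b)/2}\big)\le\tfrac12+o(1).
\]
Letting $b\downarrow\xi(u)$ proves \eqref{eq:np}.

By Theorem~\ref{thm:direction}, almost every $u$ satisfies
\[
\frac{1-(d-1)\xi(u)}2\le\max\{2\xi(u)-1,0\}.
\]
For $d=2$ this forces $\xi(u)\ge3/5$. For $d\ge3$ it forces $\xi(u)\ge1/(d-1)$, since a smaller value makes the left side positive and the right side zero. Finally, for $d=2$, Theorem~\ref{thm:normal} and \eqref{eq:np} give $\chi(u_p)\ge(1-\chi(u_p))/4$ for almost every $p$, that is, $\chi(u_p)\ge1/5$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kpz}]
Part (i) follows from Theorems~\ref{thm:direction} and~\ref{thm:normal}, since $\chi\ge0$.

For (ii), let $\nu(u)=\nabla\mu(u)/|\nabla\mu(u)|$ for curved $u$. The Hessian of $\mu$ at $u$ maps $u^\perp$ bijectively onto itself, and $\nabla\mu(u)\notin u^\perp$. Hence $|\nu(v)-\nu(u)|\ge c(u)|v-u|$ for all curved $v$ close enough to $u$. The curved directions are therefore a countable union of sets on which $\nu$ has a Lipschitz inverse. It follows that, for almost every curved $u$, the vector $p=\nu(u)$ lies outside the exceptional null set of Theorem~\ref{thm:normal}. For such $u$ we have $u_p=u$, and we combine the two theorems.

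The last assertion holds because $\xi\ge1/2$ almost everywhere when $d\le3$, by Corollary~\ref{cor:explicit}.
\end{proof}

\section{Proof of Theorem~\ref{thm:plane}}

Throughout this section $d=2$ and the weights are atomless with finite mean. Let $\Sigma=\{0,\dots,n\}\times\Z$. For $a,b\in\Z$, let $S(a,b)$ be the passage time from $(0,a)$ to $(n,b)$ among paths in $\Sigma$. Almost surely, geodesics exist and are unique, both in $\Z^2$ and in $\Sigma$. We call the latter \emph{strip geodesics}.

Let $w=\lf c_1n^{3/5}\rf$, with $c_1>0$ to be chosen. Define the tube
\[
\mathcal T(a,b)=\big\{(s,t)\in\Sigma:\ |t-a-(b-a)s/n|\le w/10\big\}.
\]
We say that $(a,b)$ is \emph{straight} if the strip geodesic from $(0,a)$ to $(n,b)$ lies in $\mathcal T(a,b)$. The probability of this event depends only on $b-a$, and we denote it by $\pi(b-a)$. We write $\langle\varphi\rangle=\frac1{n+1}\sum_{k=0}^n\varphi(k)$.

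\subsection{The cost of exchanging endpoints}

For $a<a'$ and $b<b'$, put
\[
Q(a,a';b,b')=S(a,b')+S(a',b)-S(a,b)-S(a',b').
\]

\begin{lem}\label{lem:monge}
We have $Q\ge0$, and
\[
\sum_{k\in\Z}\E Q(a,a';b+k,b'+k)\le2\,\E\tau_e\,(a'-a)(b'-b).
\]
\end{lem}

\begin{proof}
A path in $\Sigma$ from $(0,a)$ to $(n,b')$ must share a vertex with a path in $\Sigma$ from $(0,a')$ to $(n,b)$. Exchanging their parts after this vertex gives $Q\ge0$.

Let $\varphi(k)=\E S(0,k)$. By translation invariance,
\[
\E Q(0,1;k,k+1)=\varphi(k+1)+\varphi(k-1)-2\varphi(k).
\]
These terms are non-negative. Their sum over $k$ telescopes and is at most $2\E\tau_e$, because $|\varphi(k+1)-\varphi(k)|\le\E\tau_e$. Finally, $Q(a,a';b,b')$ is the sum of $Q(i,i+1;j,j+1)$ over $a\le i<a'$ and $b\le j<b'$.
\end{proof}

\subsection{Straight geodesics are rare}

\begin{prop}\label{prop:straight}
For every $J\in\N$ and $\eta>0$ there is $c_1>0$ such that $\langle\pi\rangle\le2/J+\eta/2$ for all large $n$.
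\end{prop}

\begin{proof}
For $0\le k\le n$ and $1\le i,j\le J$, put $a_i=iw$ and $b_j=k+jw$. For $i<i'$ and $j<j'$, consider the event
\[
\mathcal Z_k(i,i',j,j')=\{(a_i,b_j),\ (a_i,b_{j'})\text{ and }(a_{i'},b_{j'})\text{ are all straight}\}.
\]
If more than $2J$ of the pairs $(a_i,b_j)$ are straight, one of these events occurs. This is an elementary fact about $0$--$1$ matrices (compare \cite{FH92}). To see it, mark for each $i$ the straight pair with the smallest $j$, and for each $j$ the straight pair with the largest $i$. Any unmarked straight pair can serve as $(a_i,b_{j'})$. Taking expectations and averaging over $k$, we get
\begin{equation}\label{eq:count}
\langle\pi\rangle\le\frac2J+\sum_{i<i',\,j<j'}\big\langle\P(\mathcal Z_k(i,i',j,j'))\big\rangle+\frac{CJw}n.
\end{equation}
The last term accounts for shifting the range of $k$ by $(j-i)w$.

Fix the indices, and write $a,a',b,b'$ for $a_i,a_{i'},b_j,b_{j'}$. Let $\widetilde S(a,b)$ be the passage time from $(0,a)$ to $(n,b)$ within $\mathcal T(a,b)$. For large $n$ all the slopes involved lie in $[-1,2]$, so these times are finite. Put
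\[
\widetilde Q=\widetilde S(a,b')+S(a',b)-\widetilde S(a,b)-\widetilde S(a',b').
\]
On the event $\mathcal Z_k$, we have $\widetilde Q=Q(a,a';b,b')\ge0$.

Let $R$ be the set of edges of $\mathcal T(a,b')$ whose endpoints have first coordinate in $[n/3,2n/3]$. Over this range, the central line of $\mathcal T(a,b')$ is at vertical distance at least $w/3$ from those of $\mathcal T(a,b)$ and $\mathcal T(a',b')$. So $\widetilde S(a,b)$ and $\widetilde S(a',b')$ do not depend on the weights in $R$, and $\widetilde Q-\widetilde S(a,b')$ is non-decreasing in them. For large $n$ we have $|R|\le nw$, and every self-avoiding path crossing $\mathcal T(a,b')$ contains $n/4$ consecutive edges of $R$. Lemma~\ref{lem:smallball} with $V=nw$ therefore gives, for any fixed $M$ and large $n$,
\[
\P(0\le\widetilde Q\le q)\le3/M,\qquad q=c_M\sqrt{n/w}.
\]
On the other hand, Lemma~\ref{lem:monge} and Markov's inequality give
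\[
\big\langle\P(Q(a,a';b,b')>q)\big\rangle\le\frac{2\,\E\tau_e\,J^2w^2}{nq}\le\frac{2\,\E\tau_e\,J^2c_1^{5/2}}{c_M}.
\]
The sum in \eqref{eq:count} is thus at most $J^4\big(3/M+2\,\E\tau_e\,J^2c_1^{5/2}/c_M\big)$. We make this at most $\eta/4$ by choosing first $M$ large and then $c_1$ small.
\end{proof}

\subsection{From the strip to the plane}

Given $\eta>0$, take $J\ge8/\eta$ and then $c_1$ from Proposition~\ref{prop:straight}. Let $\rho=cn^{3/5}$ and $v=\lceil5\rho\rceil$, with $c>0$ so small that $(J+1)v\le w/10$ for large $n$.

Fix $0\le k\le n$. The \emph{height} of a vertex $(s,t)$ is $t-ks/n$. Let $A_j$ be the event that the geodesic in $\Z^2$ from $(0,jv)$ to $(n,k+jv)$ stays within distance $\rho$ of the segment joining these points. Thus $A_0=\{D((n,k))\le\rho\}$. On $A_j$, this geodesic has a subpath $\sigma_j$ that crosses $\Sigma$ from left to right, stays in $\Sigma$, and has heights in $[jv-2\rho,jv+2\rho]$. The path $\sigma_j$ is a strip geodesic.

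Let $\gamma$ be the strip geodesic from $(0,0)$ to $(n,k)$, and suppose that $A_j$ occurs for some $1\le j\le J$. If $\gamma$ had a vertex of height greater than $jv+2\rho$, it would meet $\sigma_j$ both before and after this vertex. By uniqueness, $\gamma$ would coincide with $\sigma_j$ between the two meetings, which is impossible. The same argument applies from below. Hence $(0,k)$ is straight as soon as $A_j$ occurs for some $j\in[1,J]$ and for some $j\in[-J,-1]$.

The events $A_i\setminus(A_{i+1}\cup\dots\cup A_{i+J})$, $1\le i\le J$, are disjoint and have equal probability. So $\P(A_0\setminus(A_1\cup\dots\cup A_J))\le1/J$, and likewise for negative indices. We conclude that
\[
\P\big(D((n,k))\le\rho\big)\le\pi(k)+2/J.
\]
Averaging over $k$ and using Proposition~\ref{prop:straight}, we obtain the bound $4/J+\eta/2\le\eta$.\qed

\end{document}
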